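\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
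\newcommand{\bd}{\bar\partial}
\newcommand{\tor}{\textnormal{tors}}
\newcommand{\et}{\textnormal{\'et}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title{The torsion subgroup of $\CH_0(E\times E)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ and let $X=E\times E$. We prove that the Chow group of zero-cycles on $X$ has finite torsion subgroup, with no hypothesis on $E$. The same holds for every surface dominated by $X$ over $\Q$, such as its Kummer surface, and for cycles of codimension two on any power of $E$. When $E$ is semistable, we also give an explicit finite set of primes outside which the Albanese kernel of $X$ has no torsion.
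\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $Y$ be a smooth projective variety over a number field, and let $\CH^i(Y)$ be its Chow group of cycles of codimension $i$. The torsion subgroup of $\CH^1(Y)$ is finite by the theorems of Mordell--Weil and N\'eron--Severi. Our subject is the torsion subgroup $\CH^2(Y)_\tor$ in the next codimension. If $Y$ is a surface, this is the group of torsion classes of zero-cycles. Using a method of Bloch and the theorem of Merkurjev and Suslin \cite{MS}, Colliot-Th\'el\`ene and Raskind \cite{CTR} and Salberger \cite{Sal} obtained a general finiteness theorem.

\begin{theorem}[Colliot-Th\'el\`ene--Raskind, Salberger]
If $H^2(Y,\cO_Y)=0$, then $\CH^2(Y)_\tor$ is finite.
\end{theorem}

The Chow groups of $Y$ are expected to be finitely generated, so the hypothesis should be superfluous.

\begin{conjecture}\label{conj}
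The group $\CH^2(Y)_\tor$ is finite for every smooth projective variety $Y$ over a number field.
\end{conjecture}

When $H^2(Y,\cO_Y)\neq 0$, infinitely many reductions of $Y$ may carry divisor classes that do not lift to characteristic zero, and each of them has to be accounted for by a higher Chow cycle on $Y$. Since the early 1990s, the basic test case has been the surface
\begin{equation*}
X=E\times E,
\end{equation*}
where $E$ is an elliptic curve over $\Q$. Let $N$ be the conductor of $E$. Let $T(X)$ be the \textit{Albanese kernel} of $X$, that is, the kernel of the map $\CH^2(X)\to \Z\oplus X(\Q)$ given by the degree and the sum. Conjecture \ref{conj} for $X$ says that $T(X)_\tor$ is finite.

The earlier work closest to ours is as follows.
\begin{enumerate}
\item\label{item1}
Mildenhall (1992) \cite{Mil} and Flach (1992) \cite{Fla} used modular units to construct the required higher Chow cycle on $X$ at every prime of good reduction. Flach deduced a finiteness theorem for the Selmer group of the symmetric square of $E$.

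\item\label{item2}
Langer and Saito (1996) \cite{LS} proved that $\CH^2(X)[p^\infty]$ is finite for semistable $E$, under conditions on the prime $p$ which exclude the divisors of $6N$.

\item\label{item3}
There are results of the same kind, again with some primes $p$ left out, by Langer (1997) \cite{Lan} for $p$ of multiplicative reduction, by Langer and Raskind (1999) \cite{LR} for curves with complex multiplication, and by Otsubo (2000) \cite{Ots} for the Fermat quartic surface.

\item\label{item4}
For general $Y$, Saito and Sato (2010) \cite{SS} related the finiteness of $\CH^2(Y)[p^\infty]$ to a conjecture of Bloch and Kato on the image of the $p$-adic regulator.

\item
The analogue of Conjecture \ref{conj} over $p$-adic fields is false for surfaces, by Asakura and Saito (2007) \cite{AS}.
\end{enumerate}

We prove Conjecture \ref{conj} for $X$, for every $E$. By modularity \cite{BCDT} and the Manin--Drinfeld theorem, there is a non-constant morphism $\phi: X_0(N)\to E$ over $\Q$ which sends every cusp to the origin. We fix one and denote its degree by $m$.

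\begin{theorem}\label{thm: main}
Let $E$ be any elliptic curve over $\Q$, and let $X=E\times E$. Then $\CH^2(X)_\tor$ is finite.
If moreover $E$ is semistable, then $T(X)[p^\infty]=0$ for every prime $p$ such that $E[p]$ is irreducible and
\begin{equation*}
p\nmid 6Nm\prod_{\ell\mid N}(\ell-1)\val_\ell(j_E).
\end{equation*}
\end{theorem}

\begin{corollary}\label{cor: main}
Conjecture \ref{conj} holds for $E^n$ for every $n\ge 1$. It also holds for every smooth projective surface $Y$ over $\Q$ admitting a dominant rational map $X\dashrightarrow Y$ over $\Q$, and in particular for the Kummer surface of $X$.
\end{corollary}

Several comments are in order.
\begin{enumerate}[(a)]
\item
We know of no earlier example of a surface of positive geometric genus over a number field for which the whole torsion subgroup was shown to be finite. Conjecture \ref{conj} remains open in general (see Remark \ref{rem: final}).

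\item
For $E=X_0(11)$ we can take $m=25$. Thus the order of $T(X)_\tor$ has no prime factor other than $2$, $3$, $5$ and $11$.

\item
The plan of comparing motivic cohomology with a Selmer group is that of \eqref{item2}. The cycles at good primes are those of \eqref{item1}. The duality argument of Section \ref{sec: Selmer} is Flach's, read in terms of deformations as in the work of Mazur and Weston \cite{Wes}.

\item
Two further ingredients remove all restrictions on $E$ and $p$. The first is a supply of cycles with non-trivial boundary at primes of additive reduction. They are cycles of Beilinson's type, whose integrality was studied by Scholl \cite{Sch}. The second is a direct proof of the local condition at $p$. In \eqref{item2}--\eqref{item4} this condition comes from syntomic cohomology. We obtain it from a cup product over a single valued field, which works for every $p$ and every type of reduction.

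\item
The proof also shows that the geometric part $H^1_g(\Q,\Sym^2V_pE)$ is spanned by classes of higher Chow cycles on $X$ for all $E$ and $p$, as predicted by Bloch and Kato \cite[Sec. 5]{BK90} (Remark \ref{rem: regulator}).
\end{enumerate}

Section \ref{sec: strategy} reduces Theorem \ref{thm: main} to the equality of two finite-dimensional vector spaces. Section \ref{sec: cycles} constructs cycles, which bound the smaller space from below. Sections \ref{sec: local} and \ref{sec: Selmer} place the larger space inside a Selmer group and compute the dimension of that group. The two bounds are compared in Section \ref{sec: proof}.

\subsection{Notation}\label{sec: notation}
The letters $p$, $\ell$ and $r$ stand for primes. Let $D$ be the group of order $8$ generated by the involutions
\begin{equation*}
\iota_1(P,Q)=(-P,Q),\qquad \iota_2(P,Q)=(P,-Q),\qquad s(P,Q)=(Q,P)
\end{equation*}
of $X$. Let $\ve:D\to\{\pm1\}$ be the character taking the value $-1$ at all three, and put
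\begin{equation*}
\be:=\sum_{g\in D}\ve(g)g=(1-\iota_1)(1-\iota_2)(1-s).
\end{equation*}
A superscript $\ve$ denotes the $\ve$-eigenspace of a $D$-module on which $2$ is invertible.

The coefficient field $k$ is either $\Q_p$, or $\F_p$ with $p$ odd. Accordingly, $V$ denotes $V_pE$ or $E[p]$. Let $S\subset V\otimes V$ be the space of symmetric tensors, and let $W\subset\End(V)$ be the space of endomorphisms of trace zero. The Weil pairing $\br{\ ,\ }$ identifies $S$ with $W(1)$, and the trace form then gives a perfect pairing $S\times W\to k(1)$. We also write $\br{\ ,\ }$ for the tensor square of the Weil pairing, which has values in $k(2)$. Galois cohomology is continuous cohomology, $h^i$ is the dimension of $H^i$ over $k$, and $\delta$ denotes the Kummer map of $E$ or of $\mathbf{G}_m$.

Suppose that $E$ has potentially good reduction at $\ell$. Let $\wt E_\ell$ be the resulting elliptic curve over $\ov\F_\ell$, and let $\red:E(\ov\Q_\ell)\to\wt E_\ell(\ov\F_\ell)$ be the reduction map. If $w\in\Gal(\ov\Q_\ell/\Q_\ell)$ induces the $\ell^a$th power map on $\ov\F_\ell$ with $a\geq0$, then there is a unique endomorphism $\rho_\ell(w)$ of $\wt E_\ell$, of degree $\ell^a$, such that
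\begin{equation}\label{eqn: rho}
\red(wP)=\rho_\ell(w)\red(P)
\end{equation}
(cf. \cite[Sec. 2]{ST}). It comes from the semilinear action of $w$ on the smooth model of $E$. Hence, for $w$ in the inertia group, \eqref{eqn: rho} also holds for points over any valued extension of $\ov\Q_\ell$ to which $w$ extends, preserving the valuation and acting trivially on the residue field.

Let $R_\ell\subset\End(\wt E_\ell)\otimes\Q$ be the $\Q$-algebra generated by the $\rho_\ell(w)$. It contains an element of degree $\ell$, so it is an imaginary quadratic field or a quaternion algebra. We set
\begin{equation*}
d_\ell:=\begin{cases}1&\text{if $E$ has potentially good reduction at $\ell$ and $R_\ell$ is a field},\\ 0&\text{otherwise}.\end{cases}
\end{equation*}
If $\ell\nmid N$, then $R_\ell$ is generated by the Frobenius endomorphism $\theta_\ell$, and $d_\ell=1$. The dual of an endomorphism $\theta$ is written $\hat\theta$.

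\section{The strategy: Comparing two dimensions}\label{sec: strategy}
Fix a prime $p$ and a finite set $\Sigma$ of primes containing the divisors of $Np$. Let $U=\Spec\Z\smallsetminus\Sigma$, let $\cX$ be the abelian scheme over $U$ extending $X$, and let $X_r$ be its fiber over $\F_r$. Cohomology of schemes without a subscript is motivic cohomology, and $\CH^2(\cX)=H^4(\cX,\Z(2))$.

The group $H^3(X,\Z(2))$ consists of the finite sums $\sum(Y_i,f_i)$ with $\sum\operatorname{div}(f_i)=0$, modulo tame symbols. Here $Y_i\subset X$ is an integral curve and $f_i\in\Q(Y_i)^\times$. There is an exact localization sequence \cite{Lev}
\begin{equation}\label{eqn: loc}
H^3(\cX,\Z(2))\to H^3(X,\Z(2))\xrightarrow{(\partial_r)}\bigoplus_{r\notin\Sigma}\Pic(X_r)\to\CH^2(\cX)\to\CH^2(X)\to0,
\end{equation}
where $\partial_r$ takes the part in $X_r$ of the divisors of the $f_i$ on the closures of the $Y_i$. For each $n\geq1$ we also have the exact sequence
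\begin{equation}\label{eqn: Bloch}
0\to H^3(\cX,\Z(2))/p^n\to H^3(\cX,\Z/p^n(2))\to\CH^2(\cX)[p^n]\to0.
\end{equation}
We use the Merkurjev--Suslin theorem in the form given by Geisser \cite[Th. 1.2]{Gei}.

\begin{theorem}\label{thm: MS}
The cycle map $H^3(\cX,\Z/p^n(2))\to H^3_\et(\cX,\mu_{p^n}^{\otimes2})$ is injective, and every class in its image vanishes locally for the Zariski topology. The same holds for any smooth scheme over $U$ or over $\Q$.
\end{theorem}

The \'etale cohomology of $\cX$ with coefficients in $\mu_{p^n}^{\otimes 2}$ is finite. So the three groups in \eqref{eqn: Bloch} are finite, and $\CH^2(\cX)[p^\infty]$ is cofinitely generated. Put
\begin{align*}
\cA_{\F_p}&:=\bigl(H^3(\cX,\Z(2))/p\bigr)^\ve, & \cA_{\Q_p}&:=\bigl(\Q\otimes\varprojlim H^3(\cX,\Z(2))/p^n\bigr)^\ve,\\
\cB_{\F_p}&:=H^3(\cX,\Z/p(2))^\ve, & \cB_{\Q_p}&:=\bigl(\Q\otimes\varprojlim H^3(\cX,\Z/p^n(2))\bigr)^\ve.
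\end{align*}
By \eqref{eqn: Bloch} we have $\cA_k\subseteq\cB_k$, with quotients
\begin{equation}\label{eqn: quotient}
\cB_{\F_p}/\cA_{\F_p}=\CH^2(\cX)[p]^\ve\qquad\text{and}\qquad\cB_{\Q_p}/\cA_{\Q_p}=\bigl(V_p\CH^2(\cX)\bigr)^\ve.
\end{equation}

The proof of Theorem \ref{thm: main} runs as follows. The group $D$ acts on $T(X)$ through $\ve$ (Lemma \ref{lem: Albanese}), and torsion classes on $X$ extend to torsion classes on $\cX$ (Corollary \ref{cor: Mildenhall}). So it is enough to prove $\cA_k=\cB_k$ for $k=\Q_p$ and all $p$, and for $k=\F_p$ and almost all $p$. For each $\ell$ with $d_\ell=1$ we construct a cycle $z_\ell$ (Theorem \ref{thm: cycles}), and these cycles give
\begin{equation*}
\dim\cA_k\geq\sum_{\ell\in\Sigma}d_\ell.
\end{equation*}
In the other direction, $\cB_k$ embeds in $H^1_\et(U,S)$ (Lemma \ref{lem: Kunneth}). Its image satisfies a local condition at $p$ (Theorem \ref{thm: local}), and the Selmer group defined by that condition has dimension $\sum_{\ell\in\Sigma}d_\ell$ (Theorem \ref{thm: Selmer} and Lemma \ref{lem: invariants}).

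We now prove the three lemmas mentioned above.

\begin{lemma}\label{lem: Albanese}
The group $D$ acts on $T(X)$ through $\ve$. In particular, $\be$ acts on it as multiplication by $8$.
\end{lemma}
\begin{proof}
Let $g$ be one of $\iota_1$, $\iota_2$ and $s$, and let $\pi:X\to X/g$ be the quotient map. The surface $X/g$ is a projective line bundle over $E$, and the composite $X\to E$ is a projection or the sum. Thus $\CH_0(X/g)=\Z\oplus E(\Q)$, and $\pi_*$ kills $T(X)$. For $x\in T(X)$ we get $x+gx=\pi^*\pi_*x=0$.
\end{proof}

\begin{lemma}\label{lem: Kunneth}
There is a natural isomorphism $H^3_\et(\cX,k(2))^\ve\simeq H^1_\et(U,S)$, by which we regard $\cB_k$ as a subspace of $H^1_\et(U,S)$. If $x\in\cB_k$, then for every field $K\supset\Q$ and all $P,Q\in E(K)$ we have
\begin{equation}\label{eqn: vanishing}
\br{x,\,\delta P\cup\delta Q}=0\quad\text{in }H^3(K,k(2)).
\end{equation}
\end{lemma}
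\begin{proof}
On the K\"unneth component $H^a\otimes H^b$ of the geometric cohomology of $X$, the involutions $\iota_1$ and $\iota_2$ act by $(-1)^a$ and $(-1)^b$. On $H^1\otimes H^1$, the involution $s$ acts by $v\otimes w\mapsto-w\otimes v$. Hence $H^i_\et(X_{\ov\Q},k(2))^\ve$ is $S$ for $i=2$ and is zero otherwise. The Leray spectral sequence gives the isomorphism, and $\cB_k$ injects by Theorem \ref{thm: MS}.

Let $\kappa_i\in H^1_\et(\cX,V)$ be the pullback, by the $i$th projection, of the class of the covering $[p]$ (or of the tower of coverings $[p^n]$) of the elliptic curve. The involution $\iota_i$ changes the sign of $\kappa_i$ and fixes the other class, while $s$ exchanges the two classes. For $x\in H^1_\et(U,S)$, the class $\br{x,\kappa_1\cup\kappa_2}$ therefore lies in $H^3_\et(\cX,k(2))^\ve$, and it corresponds to $\pm x$. Its pullback by the point $(P,Q)$ is the left side of \eqref{eqn: vanishing}.

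For $k=\F_p$, this pullback vanishes by Theorem \ref{thm: MS}. For $k=\Q_p$, the same theorem shows that a non-zero multiple of it comes from the kernel of
\begin{equation*}
H^3(K,\Z_p(2))\to\varprojlim H^3(K,\mu_{p^n}^{\otimes2}).
\end{equation*}
This kernel is $\varprojlim^1H^2(K,\mu_{p^n}^{\otimes2})$. It is zero, because $H^2(K,\mu_{p^n}^{\otimes2})=K_2(K)/p^n$ by \cite{MS} and so the transition maps are surjective.
\end{proof}

\begin{lemma}\label{lem: invariants}
Fix $\ell$. The equality $h^0(\Q_\ell,W)=d_\ell$ holds for $k=\Q_p$ and all $p\neq\ell$, and for $k=\F_p$ and almost all $p$. If $E$ has potentially multiplicative reduction at $\ell$, it holds for $k=\F_p$ whenever $p\nmid2\ell(\ell-1)\val_\ell(j_E)$.
\end{lemma}
\begin{proof}
Suppose that the reduction is potentially multiplicative. A quadratic twist does not change $W$, so we may assume that $E$ is a Tate curve. If $\val_\ell(j_E)\neq0$ in $k$, then some element of inertia acts on $V$ as a non-trivial unipotent. The elements of $W$ commuting with it form the line $\Hom(k,k(1))=k(1)$. This line has no non-zero invariants if $\ell\neq1$ in $k$.

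Suppose that the reduction is potentially good. The elements $w$ of Section \ref{sec: notation} are dense in the Galois group, and they act on $V$ through $\rho_\ell$. Let $\cO\subset R_\ell$ be the order generated by the $\rho_\ell(w)$. If $k=\Q_p$, or if $p$ does not divide the discriminant of $\cO$, then $\cO\otimes k$ acts faithfully on $V$. Its commutant in $\End(V)$ has dimension $2$ if $R_\ell$ is a field, and dimension $1$ otherwise.
\end{proof}

\section{Higher Chow cycles from modular units}\label{sec: cycles}
Let $\ell$ be a prime of potentially good reduction, and let $L\subset\ov\Q_\ell$ be a finite extension of $\Q_\ell$ over which $E$ has good reduction. For $z\in H^3(X,\Z(2))$, the boundary of $z$ on the smooth model of $X_L$ is a divisor class on $\wt E_\ell\times\wt E_\ell$. As a correspondence it induces an endomorphism of $\wt E_\ell$. Dividing by the ramification index of $L$, we obtain a homomorphism
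\begin{equation*}
\bd_\ell:H^3(X,\Z(2))\to\End(\wt E_\ell)\otimes\Q
\end{equation*}
which does not depend on $L$. Its image $\Lambda_\ell$ is a free $\Z$-module of finite rank, and $\Lambda_\ell\subset\End(\wt E_\ell)$ if $\ell\nmid N$. The involutions $\iota_i$ change the sign of the endomorphism, and $s$ replaces it by its dual. Thus
\begin{equation}\label{eqn: e boundary}
\bd_\ell(\be z)=4(h-\hat h),\qquad\text{where }h=\bd_\ell(z).
\end{equation}
The aim of this section is the following theorem.

\begin{theorem}\label{thm: cycles}
For every prime $\ell$ with $d_\ell=1$, there is a class $z_\ell\in H^3(X,\Z(2))$ such that:
\begin{enumerate}
\item $\partial_r(z_\ell)=0$ for every prime $r\nmid N\ell$;
\item $\bd_r(z_\ell)=0$ for every prime $r\neq\ell$ of potentially good reduction;
\item $\bd_\ell(z_\ell)\notin\Q$;
\item if $\ell\nmid N$, then $\partial_\ell(z_\ell)$ is $12m$ times the class of the graph of $\theta_\ell$.
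\end{enumerate}
\end{theorem}

\subsection{The boundary of a cycle}
Let $C$ be a connected smooth projective curve over $\Q$, not necessarily geometrically connected. Let $\varphi=(\varphi_1,\varphi_2):C\to X$ be a non-constant morphism, and let $u\in\Q(C)^\times$ be a function whose zeros and poles all map to the origin. Since $\operatorname{div}(u)$ has degree zero, we have $\varphi_*\operatorname{div}(u)=0$. So the image of $C$, together with the norm of $u$, defines a class
\begin{equation*}
z(C,\varphi,u)\in H^3(X,\Z(2)).
\end{equation*}

Let $r$ be a prime of potentially good reduction for $E$. Choose a regular semistable model of $C$ over the integers of a large finite extension of $\Q_r$. By a \textit{component of $C$ at $r$} we mean the normalization $Z$ of an irreducible component of its geometric special fiber. Each $Z$ defines a valuation $v_Z$, normalized by $v_Z(r)=1$. A morphism from the generic fiber of a regular model to an abelian scheme extends to the model, so we get maps $\varphi_{i,Z}:Z\to\wt E_r$. Taking divisors commutes with proper pushforward, and the horizontal part of the divisor of $u$ pushes forward to zero. Hence
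\begin{equation}\label{eqn: boundary}
\bd_r\,z(C,\varphi,u)=\sum_Zv_Z(u)\cdot(\varphi_{2,Z})_*(\varphi_{1,Z})^*.
\end{equation}
The term for $Z$ vanishes if $\varphi_{1,Z}$ is constant, for example if $Z$ is rational. If $\varphi_{2,Z}=\theta\circ\varphi_{1,Z}$ for an endomorphism $\theta$, then the term is $v_Z(u)\deg(\varphi_{1,Z})\,\theta$.

\subsection{Modular curves}
Let $N'=N_0\ell^n$ with $\ell\nmid N_0$ and $n\geq1$. Let $C_0$ be $X_0(N')$ or $X_1(N')$, in the model over $\Q$ whose function field consists of the modular functions with rational $q$-expansion. The $\ell$-adic Gauss valuation on $q$-expansions defines a component $Z_\infty$ of $C_0$ at $\ell$. Let $Z_0$ be its image under the Fricke involution $\tau\mapsto-1/N'\tau$. We always use models on which both occur. The function field of $Z_\infty$ lies in $\ov\F_\ell((q))$. So the inertia group at $\ell$, which acts on $\ov\Q_\ell(C_0)$ through the coefficients of $q$-expansions, preserves $v_{Z_\infty}$ and acts trivially on its residue field.

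Consider the modular unit
\begin{equation}\label{eqn: unit}
u:=\ell^{12n}\,\Delta(\ell^n\tau)/\Delta(\tau)\in\Q(C_0)^\times.
\end{equation}

\begin{lemma}\label{lem: unit}
We have $v_{Z_\infty}(u)=12n$ and $v_{Z_0}(u)=0$. Let $Z$ be a component of $C_0$ at a prime $r\neq\ell$. If $v_Z(j)\geq0$, then $v_Z(u)=0$. If $v_Z(j)<0$, then $Z$ is rational.
\end{lemma}
\begin{proof}
The Fricke involution takes $u$ to $\Delta(N_0\tau)/\Delta(N'\tau)$, and $\Delta$ is a unit of $\Z((q))$. This gives the first assertion. Both $u$ and $u^{-1}$ are integral over $\Z[1/\ell][j]$ \cite[Ch. 12]{Lang}, which gives the second. By Tate uniformization, the locus $|j|>1$ in the $r$-adic analytic curve attached to $C_0$ is geometrically a disjoint union of open discs, one around each cusp. A component lying in such a disc is rational.
\end{proof}

We also need the good reduction theorem of Katz and Mazur \cite[Chs. 13--14]{KM} (see also \cite[Ch. 3]{MW}). For $C_0=X_1(N')$, the components $Z_\infty$ and $Z_0$ are the two Igusa curves of level $\ell^n$. Call a subspace of cohomology \textit{primitive} if the diamond operators in $(\Z/\ell^n\Z)^\times$ act on it through primitive characters. The theorem identifies the primitive part of $H^1$ of the generic fiber with the sum of the primitive parts of $H^1(Z_\infty)$ and $H^1(Z_0)$. The sum of the spaces $H^1(Z)$ over all components is a subquotient of $H^1$ of the generic fiber. So the sum over the remaining components has no primitive part, and we obtain the following statement.

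\begin{theorem}[Katz--Mazur]\label{thm: KM}
Let $g$ be a newform of weight $2$ and level $N'$ whose character has conductor divisible by $\ell^n$. Let $A_g$ be the quotient of $J_1(N')$ attached to $g$, and let $\pi:X_1(N')\to A_g$ be the natural map sending $\infty$ to $0$. Then $A_g$ has potentially good reduction at $\ell$, and the reduction of $\pi$ is constant on every component at $\ell$ other than $Z_\infty$ and $Z_0$.
\end{theorem}

\begin{lemma}\label{lem: nonconstant}
In the situation of Theorem \ref{thm: KM}, the reduction of $\pi$ is not constant on $Z_\infty$.
\end{lemma}
\begin{proof}
The Fricke involution takes each Galois conjugate of $g$ to a multiple of its complex conjugate. So it induces an automorphism of $A_g$ over $\ov\Q$, compatible with $\pi$ up to translation. If $\pi$ were constant on $Z_\infty$, it would then be constant on $Z_0$, and hence on every component. But the pullback of an ample line bundle by $\pi$ has positive degree on the generic fiber, and therefore on the special fiber.
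\end{proof}

\subsection{Proof of Theorem \ref{thm: cycles}}
Since $R_\ell$ is commutative, $\rho_\ell$ defines a character of the Weil group of $\Q_\ell$. By local class field theory, its restriction to inertia factors through $\Z_\ell^\times=\Gal(\Q(\mu_{\ell^\infty})/\Q)$. Call this restriction $\chi$. It has finite order. We embed $R_\ell$ in $\C$ and regard $\chi$ also as a Dirichlet character of $\ell$-power conductor. For $p\ne\ell$, inertia at $\ell$ acts on $V_pE$ with characters $\chi$ and $\chi^{-1}$. Let $F\subset\Q(\mu_{\ell^\infty})$ be the cyclic field cut out by $\chi$. It is totally ramified at $\ell$ and unramified at all other primes.

In each of two cases, we choose a curve $C_0$ as above with $N_0\mid N$, and morphisms $\varphi_1,\varphi_2:C_0\otimes F\to E$ sending every cusp to the origin. We regard $C=C_0\otimes F$ as a curve over $\Q$ and put
\begin{equation*}
z_\ell:=z(C,\varphi,u),
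\end{equation*}
with $u$ as in \eqref{eqn: unit}. Properties (1) and (2) hold for any such choice. Indeed, at a prime $r\nmid N\ell$ the curve $C$ has a smooth model, and $u$ is a unit at the generic points of its special fiber by Lemma \ref{lem: unit}. This proves (1). By the same lemma, every term of \eqref{eqn: boundary} vanishes when $r\neq\ell$, which proves (2).

\medskip
\noindent\textit{Case 1: $\chi$ has order $1$ or $2$.}
The twist $E'$ of $E$ by $\chi$ has good reduction at $\ell$. Let $N_0$ be its conductor, and let $\phi':X_0(N_0)\to E'$ be a non-constant morphism over $\Q$ sending every cusp to the origin. If $\ell\nmid N$, then $F=\Q$ and $E'=E$, and we take $\phi'=\phi$. Let $C_0=X_0(N_0\ell)$, and let $\alpha,\beta:C_0\to X_0(N_0)$ be the degeneracy maps $\tau\mapsto\tau$ and $\tau\mapsto\ell\tau$. Identify $E'$ with $E$ over $F$, and put
\begin{equation*}
\varphi_1=\phi'\circ\alpha\qquad\text{and}\qquad\varphi_2=\phi'\circ\beta.
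\end{equation*}

By Deligne and Rapoport \cite{DR}, the curve $C_0$ has a regular semistable model over $\Z_\ell$ whose components are $Z_\infty$, $Z_0$ and rational curves. Moreover, $\alpha$ maps $Z_\infty$ isomorphically onto the reduction of $X_0(N_0)$. On $Z_\infty$ the map $\beta$ is $\alpha$ followed by Frobenius, because $f(q^\ell)=f(q)^\ell$ for $f\in\F_\ell((q))$. Hence $\varphi$ maps $Z_\infty$ with degree $\deg\phi'$ onto the graph of the Frobenius endomorphism $\theta'$ of the reduction of $E'$. As $v_{Z_\infty}(u)=12$ and $v_{Z_0}(u)=0$, this proves (4).

In general, the two embeddings of a quadratic field $F$ give maps $\varphi$ which differ by a sign, and so they contribute equally to \eqref{eqn: boundary}. Thus
\begin{equation*}
\bd_\ell(z_\ell)=12\,[F:\Q]\deg(\phi')\,\theta'.
\end{equation*}
Since $\theta'$ has degree $\ell$, it does not lie in $\Q$. This proves (3).

\medskip
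\noindent\textit{Case 2: $\chi$ has order greater than $2$.}
Let $f$ be the newform of $E$, and let $g$ be the newform attached to $f\otimes\chi$. The character of $g$ is $\chi^2$. Let $\ell^n$ be the conductor of $\chi^2$, so that $n\geq1$. Inertia at $\ell$ acts on the Galois representation of $g$ with characters $1$ and $\chi^{\pm2}$. By Carayol \cite{Car}, the level of $g$ is therefore $N'=N_0\ell^n$, where $N_0$ is the prime-to-$\ell$ part of $N$. So Theorem \ref{thm: KM} applies to $g$. We take $C_0=X_1(N')$.

Every conjugate of $g$ is a twist of $f$ by a power of $\chi$. Hence, as a representation of $\Gal(\ov\Q/F)$, the rational Tate module of $A_g$ is a sum of copies of that of $E$. By Faltings' isogeny theorem, $A_g$ is isogenous over $F$ to a power of $E$. Fix an embedding $F\subset\ov\Q_\ell$. By Lemma \ref{lem: nonconstant}, there is a homomorphism $\psi:A_g\to E$ over $F$ such that the reduction of $\psi\circ\pi$ is not constant on $Z_\infty$. By the Manin--Drinfeld theorem, after multiplying $\psi$ by a positive integer we may assume that $\psi\circ\pi$ sends every cusp to the origin. Let $\sigma$ be an element of the inertia group at $\ell$ which generates $\Gal(F/\Q)$, and put
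\begin{equation*}
\varphi_1=\psi\circ\pi\qquad\text{and}\qquad\varphi_2=\sigma(\varphi_1)=\sigma(\psi)\circ\pi.
\end{equation*}

Over $\ov\Q_\ell$, the curve $C$ is a disjoint union of copies of $C_0$ indexed by $0\leq i<[F:\Q]$. On the $i$th copy, $\varphi$ is the pair $(\sigma^i\varphi_1,\sigma^{i+1}\varphi_1)$. By Theorem \ref{thm: KM} and Lemma \ref{lem: unit}, only the component $Z_\infty$ of each copy contributes to \eqref{eqn: boundary}. Apply \eqref{eqn: rho} to the point $\sigma^i\varphi_1$ of $E$ over the valued field $(\ov\Q_\ell(C_0),v_{Z_\infty})$. This gives
\begin{equation*}
(\sigma^{i+1}\varphi_1)_{Z_\infty}=\rho_\ell(\sigma)\circ(\sigma^i\varphi_1)_{Z_\infty}.
\end{equation*}
In particular, all these maps have the same positive degree, and
\begin{equation*}
\bd_\ell(z_\ell)=12n\,[F:\Q]\deg(\varphi_{1,Z_\infty})\,\rho_\ell(\sigma).
\end{equation*}
The automorphism $\rho_\ell(\sigma)=\chi(\sigma)$ has order greater than $2$, so it does not lie in $\Q$. This proves (3). \qed

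\medskip
Property (4) has the following consequence, which is due to Mildenhall \cite{Mil}.

\begin{corollary}\label{cor: Mildenhall}
The map $(\partial_r)$ in \eqref{eqn: loc} has torsion cokernel. Hence $\CH^2(\cX)[p^\infty]$ maps onto $\CH^2(X)[p^\infty]$.
\end{corollary}
\begin{proof}
Let $r\notin\Sigma$. The endomorphism algebra of $E$ over $\F_r$ is $\Q(\theta_r)$, and $\Pic^0(X_r)$ is finite. So $\Pic(X_r)\otimes\Q$ is spanned by the two axes, the diagonal and the graph of $\theta_r$. The first three curves lift to $X$, and each is the boundary of its lift equipped with the constant function $r$. A non-zero multiple of the fourth is the boundary of $z_r$. None of these four classes has a boundary at any other prime outside $\Sigma$. This proves the first assertion. By \eqref{eqn: loc}, the surjection $\CH^2(\cX)\to\CH^2(X)$ then has torsion kernel, which gives the second.
\end{proof}

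\section{The local condition at $p$}\label{sec: local}
We now use \eqref{eqn: vanishing}, for one well-chosen field $K$, to constrain the restrictions to $\Q_p$ of the classes in $\cB_k$.

\begin{theorem}\label{thm: local}
Suppose that $k=\Q_p$, or that $k=\F_p$ and $p\nmid6N$. There is a subspace $\cL\subseteq H^1(\Q_p,S)$, independent of $\Sigma$, which contains the restriction of every element of $\cB_k$ and satisfies
\begin{equation}\label{eqn: dim L}
\dim\cL=h^0(\Q_p,S)+2+d_p.
\end{equation}
\end{theorem}

\subsection{Proof for $k=\Q_p$}
We take $\cL=H^1_g(\Q_p,S)$, the subspace of classes of de Rham extensions. By \cite[Prop. 3.8 and Cor. 3.8.4]{BK90},
\begin{equation*}
\dim H^1_g(\Q_p,S)=h^0(\Q_p,S)+\dim\bigl(D_{\rm dR}(S)/{\rm Fil}^0\bigr)+\dim D_{\rm cris}(W)^{\varphi=1}.
\end{equation*}
The Hodge--Tate weights of $S$ are $0$, $1$ and $2$, so the middle term is $2$. The last term is the dimension of the space of trace zero endomorphisms of the Weil--Deligne representation attached to $V$ at $p$. After extension of scalars, this representation agrees with the one given by $V_\ell E$ for $\ell\neq p$. (See \cite[App. B]{CDT} in the potentially good case; for a twist of a Tate curve both are the same twist of the special representation.) By Lemma \ref{lem: invariants} the last term is $d_p$, and \eqref{eqn: dim L} follows.

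Let $L$ be a finite extension of $\Q_p$ over which $E$ has good or split multiplicative reduction. Let $\cG$ be the identity component of the N\'eron model over $\cO_L$. Let $K$ be the completion of the function field $L(X)$ at the valuation defined by the special fiber of $\cG\times\cG$. The two projections are points $P,Q\in\cG(\cO_K)$. Write $\C_L\subset\C_K$ for the completed algebraic closures of $L$ and $K$, and $\lambda\in H^1(L,\Q_p)$ for the logarithm of the cyclotomic character. We use three known facts.
\begin{enumerate}[(i)]
\item (Tate \cite{Tat}.) The groups $H^0(L,\C_L(i))$ and $H^1(L,\C_L(i))$ vanish for $i\neq0$. For $i=0$ they are $L$ and $L\lambda$. Also, $V\otimes\C_L\simeq\C_L\oplus\C_L(1)$.

\item (Fontaine \cite{Fon}.) There are compatible Galois-equivariant isomorphisms
\begin{equation*}
\Q\otimes T_p\Omega_{\cO_{\ov L}/\cO_L}\simeq\C_L(1)\qquad\text{and}\qquad\Q\otimes T_p\Omega_{\cO_{\ov K}/\cO_L}\simeq\C_K(1),
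\end{equation*}
linear over $\C_L$ and $\C_K$, which send $(\dlog\zeta_{p^n})_n$ to $(\zeta_{p^n})_n$. The second follows from the first, because $\cO_{\ov K}\otimes\Omega_{\cO_{\ov L}/\cO_L}$ is the torsion submodule of $\Omega_{\cO_{\ov K}/\cO_L}$ \cite[Sec. 6.5]{GR}.

\item (Hyodo \cite[Th. 1]{Hyo}.) If $b,b'\in\cO_K^\times$ lift a $p$-basis of the residue field of $K$, then $\lambda\cup\delta b\cup\delta b'$ is a basis of the $K$-vector space $H^3(K,\C_K(2))$.
\end{enumerate}

Let $v_0$ be a non-zero Galois-invariant vector of $V\otimes\C_L$, and put
\begin{equation*}
\eta:=\br{v_0,\ \cdot\ }:V\to\C_L(1).
\end{equation*}
We claim that
\begin{equation}\label{eqn: nonzero}
\lambda\cup\eta(\delta P)\cup\eta(\delta Q)\neq0\quad\text{in }H^3(K,\C_K(2)).
\end{equation}

Let $\omega$ be a generator of the invariant differentials on $\cG$. In the local ring of $\cG$ at the generic point of its special fiber, choose a unit whose reduction is a separating variable. Then $\omega$ is a unit times its logarithmic differential. Pulling back by $P$ and $Q$, we get
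\begin{equation*}
P^*\omega=a\dlog b\qquad\text{and}\qquad Q^*\omega=a'\dlog b',
\end{equation*}
where $a,a',b,b'\in\cO_K^\times$, and $b,b'$ lift a $p$-basis of the residue field.

Let $T^0\subseteq T_pE$ be the Tate module of $\cG(\cO_{\ov L})$. It is $T_pE$ in the good case and $\Z_p(1)$ in the multiplicative case. The map $R\mapsto R^*\omega$ from $\cG(\cO_{\ov K})$ to $\Omega_{\cO_{\ov K}/\cO_L}$ is additive and Galois-equivariant. By (ii), on torsion points it induces an equivariant map $\Phi:T^0\to\C_L(1)$. The group $\cG(\cO_{\ov K})$ is $E(\ov K)$ or $\cO_{\ov K}^\times$, so it is divisible. Choose compatible $p^n$th division points $P_n$ of $P$ in it, and compatible $p^n$th roots $b_n$ of $b$. Then
\begin{equation*}
(P_n^*\omega-a\dlog b_n)_n\in T_p\Omega_{\cO_{\ov K}/\cO_L}.
\end{equation*}
The Kummer cocycle of $(P_n)_n$ has values in $T^0$. Taking the coboundary of the element above, we find
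\begin{equation*}
\Phi(\delta P)=a\,\delta b\quad\text{in }H^1(K,\C_K(1)).
\end{equation*}
In the same way $\Phi(\delta Q)=a'\,\delta b'$. By (iii), $\lambda\cup\Phi(\delta P)\cup\Phi(\delta Q)\neq0$, and in particular $\Phi\neq0$.

By (i), the equivariant maps $T^0\to\C_L(1)$ form a line over $L$. The restriction of $\eta$ to $T^0$ is non-zero, because $T_pE/T^0$ is $0$ or $\Z_p$, which has no non-zero equivariant map to $\C_L(1)$. So this restriction lies in $L^\times\Phi$, and \eqref{eqn: nonzero} follows.

Now let $x\in\cB_{\Q_p}$. We have $S\otimes\C_L\simeq\C_L\oplus\C_L(1)\oplus\C_L(2)$, where the first summand is spanned by $v_0\otimes v_0$. By (i), the image of $x$ in $H^1(L,S\otimes\C_L)$ is $c\lambda\cdot v_0\otimes v_0$ for some $c\in L$. Mapping \eqref{eqn: vanishing} to $H^3(K,\C_K(2))$ gives
\begin{equation*}
c\cdot\lambda\cup\eta(\delta P)\cup\eta(\delta Q)=0.
\end{equation*}
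Hence $c=0$ by \eqref{eqn: nonzero}. By (i) again, $S\otimes\C_L(i)$ has no $H^0$ or $H^1$ for $i\geq1$. Therefore $H^1(L,S\otimes B_{\rm dR}^+)$ injects into $H^1(L,S\otimes\C_L)$, and $x$ vanishes in $H^1(L,S\otimes B_{\rm dR})$. So the extension defined by $x$ is de Rham over $L$, and hence over $\Q_p$. \qed

\subsection{Proof for $k=\F_p$}
Here $p\geq5$ is a prime of good reduction, and $d_p=1$. By the local Euler characteristic formula and local duality,
\begin{equation*}
h^1(\Q_p,S)=h^0(\Q_p,S)+3+h^0(\Q_p,W).
\end{equation*}
If $h^0(\Q_p,W)=0$, we take $\cL=H^1(\Q_p,S)$ and are done.

Suppose that $h^0(\Q_p,W)\neq0$. In the supersingular case $V$ is absolutely irreducible over $\Q_p$, so $E$ must be ordinary at $p$. Then $V$ is an extension of an unramified character $\nu$ by the ramified character $\nu^{-1}(1)$. It has a non-scalar endomorphism, so the extension splits and $h^0(\Q_p,W)=1$. In particular, $\nu^2$ is a direct summand of $S$. For $x\in H^1(\Q_p,S)$, let $x_0\in H^1(\Q_p,\nu^2)$ be its projection, and put
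\begin{equation*}
\cL:=\{x\in H^1(\Q_p,S):x_0\text{ is unramified}\}.
\end{equation*}
Since $H^2(\Q_p,\nu^2)=0$, the unramified classes have codimension one in $H^1(\Q_p,\nu^2)$. This gives \eqref{eqn: dim L}.

Let $L=\Q_p^{\rm nr}(\zeta_p)$, with uniformizer $\varpi=1-\zeta_p$, and let $\cG$ be the smooth model of $E$ over $\cO_L$. Let $\cO_K$ be the strict henselization of the local ring of $\cG\times\cG$ at the generic point of its special fiber. Write $K$ for its fraction field and $\mathfrak{k}$ for its residue field. As before, let $P,Q\in\cG(\cO_K)$ be the two projections.

The connected part of $\cG[p]$ is $\mu_p$, and multiplication by $p$ factors as $\cG\to\cG/\mu_p\to\cG$. The second map is finite \'etale, so $P$ and $Q$ lift to $\cO_K$-points of $\cG/\mu_p$. The fibers of the first map over these lifts are $\mu_p$-torsors over $\cO_K$. They are given by units $b,b'\in\cO_K^\times$, and $\delta P$, $\delta Q$ are the images of $\delta b$, $\delta b'$ under $\mu_p\subset V$.

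On the special fiber, $\cG\times\cG\to\cG/\mu_p\times\cG/\mu_p$ is purely inseparable of degree $p^2$. Its fiber over the generic point is the spectrum of a field, and it remains so after a separable extension. Thus the reductions of $b$ and $b'$ satisfy $[\mathfrak{k}(\bar b^{1/p},\bar b'^{1/p}):\mathfrak{k}]=p^2$. Equivalently,
\begin{equation}\label{eqn: independent}
\dlog\bar b\wedge\dlog\bar b'\neq0\quad\text{in }\Omega^2_{\mathfrak{k}}.
\end{equation}

Let $x\in\cB_{\F_p}$, and suppose that $x_0$ is ramified. Since $[L:\Q_p^{\rm nr}]$ is prime to $p$, the restriction of $x_0$ to $L$ is non-zero. It is the Kummer class of some $c\in L^\times$ which is not a $p$th power. The Weil pairing identifies $V/\mu_p$ with the dual of $\mu_p$, so \eqref{eqn: vanishing} says that
\begin{equation}\label{eqn: symbol}
\delta c\cup\delta b\cup\delta b'=0\quad\text{in }H^3(K,\mu_p^{\otimes3}).
\end{equation}
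The residue field of $L$ is algebraically closed, so every element of $1+\varpi^p\cO_L$ is a $p$th power. We may therefore assume that either the valuation of $c$ is prime to $p$, or $c=1+t\varpi^i$ with $t\in\cO_L^\times$ and $0<i<p$.

We now use the results of Bloch and Kato on henselian discretely valued fields \cite[Cor. 1.4.1 and Th. 5.12]{BK86}. They identify $H^3(K,\mu_p^{\otimes3})$ with $K_3^M(K)/p$. For $0<i<p$, they also identify the $i$th graded piece of the unit filtration on this group with $\Omega^2_{\mathfrak{k}}$, in such a way that
\begin{equation*}
\{1+t\varpi^i,b,b'\}\longmapsto\bar t\,\dlog\bar b\wedge\dlog\bar b'.
\end{equation*}
If $c=1+t\varpi^i$, then $\{c,b,b'\}\neq0$ by \eqref{eqn: independent}. If the valuation of $c$ is prime to $p$, then the tame symbol of $\{c,b,b'\}$ is a non-zero multiple of $\{\bar b,\bar b'\}\in K_2(\mathfrak{k})/p$, which is non-zero by \eqref{eqn: independent}. Both cases contradict \eqref{eqn: symbol}. So $x_0$ is unramified. \qed

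\section{The dimension of a Selmer group}\label{sec: Selmer}
With $\cL$ as in Theorem \ref{thm: local}, define
\begin{equation*}
\Sel_k:=\{x\in H^1_\et(U,S):\text{the restriction of $x$ to $\Q_p$ lies in }\cL\}.
\end{equation*}
Thus $\cB_k\subseteq\Sel_k$.

\begin{theorem}\label{thm: Selmer}
Suppose that $k=\Q_p$, or that $k=\F_p$, $p\nmid6Nm$ and $E[p]$ is irreducible. Then
\begin{equation*}
\dim\Sel_k=d_p+\sum_{\ell\in\Sigma,\ \ell\neq p}h^0(\Q_\ell,W).
\end{equation*}
\end{theorem}
\begin{proof}
The representation $\rho$ of $\Gal(\ov\Q/\Q)$ on $V$ is irreducible and odd, so it is absolutely irreducible. Hence $h^0(\Q,W)=0$. Also $h^0(\Q,S)=0$, because $V$ and $V(1)$ have different determinants. Finally, $h^0(\R,S)=2$.

Let $\Sel'\subseteq H^1_\et(U,W)$ be the dual Selmer group. It consists of the classes which are orthogonal to $\cL$ at $p$ and trivial at the other primes of $\Sigma$. Poitou--Tate duality and the global Euler characteristic formula give the Greenberg--Wiles formula (cf. \cite[Sec. 2.3]{DDT}):
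\begin{equation*}
\dim\Sel_k-\dim\Sel'=-2+\bigl(\dim\cL-h^0(\Q_p,S)\bigr)+\sum_{\ell\in\Sigma,\ \ell\neq p}\bigl(h^1(\Q_\ell,S)-h^0(\Q_\ell,S)\bigr).
\end{equation*}
For $\ell\neq p$ we have $h^1(\Q_\ell,S)-h^0(\Q_\ell,S)=h^0(\Q_\ell,W)$. In view of \eqref{eqn: dim L}, it remains to show that $\Sel'=0$.

Let $y$ be a cocycle, unramified outside $\Sigma$, whose class lies in $\Sel'$. Let $r\notin\Sigma$, and let $\Fr_r$ be an arithmetic Frobenius element at $r$. By Theorem \ref{thm: cycles}(1) and \eqref{eqn: loc}, the class $\be z_r$ extends to $\cX\smallsetminus X_r$. So it defines a class
\begin{equation*}
c_r\in H^1_\et(U\smallsetminus\{r\},S).
\end{equation*}
By Theorem \ref{thm: local}, applied to $\Sigma\cup\{r\}$, the restriction of $c_r$ to $\Q_p$ lies in $\cL$.

Consider the local Tate pairings of $c_r$ with $y$. They vanish at the primes of $\Sigma$ by the definition of $\Sel'$. They vanish at the primes outside $\Sigma\cup\{r\}$, where both classes are unramified, and at the real place because $2\in k^\times$. Their sum is zero, so the pairing at $r$ vanishes too.

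Since $y$ is unramified at $r$, that pairing equals $\pm\tr(\gamma\cdot y(\Fr_r))$, where $\gamma\in H^0(\F_r,W)$ is the residue of $c_r$. Up to sign, the cycle maps carry $\partial_r$ to the residue map in \'etale cohomology (cf. \cite{Fla, Wes}). So $\pm\gamma$ is the endomorphism of $V$ induced by $\partial_r(\be z_r)$. By \eqref{eqn: e boundary} and Theorem \ref{thm: cycles}(4), this endomorphism is
\begin{equation*}
48m(\theta_r-\hat\theta_r)=48m\bigl(2\rho(\Fr_r)-\tr\rho(\Fr_r)\bigr).
\end{equation*}
Now $96m\neq0$ in $k$, and the values of $y$ have trace zero. Hence $\tr(y(\Fr_r)\rho(\Fr_r))=0$ for all $r\notin\Sigma$. By the Chebotarev density theorem,
\begin{equation*}
\tr(y(g)\rho(g))=0\qquad\text{for all }g\in\Gal(\ov\Q/\Q).
\end{equation*}

In other words, the first-order deformation of $\rho$ given by $y$ has constant trace. Such a deformation is trivial, by the following standard argument. Extend $g\mapsto y(g)\rho(g)$ linearly to a map $\xi$ on the group algebra over $k$. Then $\xi(ab)=\xi(a)\rho(b)+\rho(a)\xi(b)$ and $\tr\xi=0$. If $\rho(a)=0$, then $\tr(\xi(a)\rho(b))=\tr\xi(ab)=0$ for all $b$. Since $\rho$ maps the group algebra onto $\End(V)$, this forces $\xi(a)=0$. So $\xi$ descends to a derivation of $\End(V)$, which is inner. It follows that $y$ is a coboundary in $\End(V)=W\oplus k$, and hence in $W$.
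\end{proof}

\section{Proof of the main theorem}\label{sec: proof}
Call a prime $p$ \textit{large} if it has the following three properties.
\begin{enumerate}[(L1)]
\item We have $p\nmid6Nm$, and $E[p]$ is irreducible.
\item For $k=\F_p$ and every $\ell\mid N$, we have $h^0(\Q_\ell,W)=d_\ell$.
\item For every $\ell\mid N$ with $d_\ell=1$, we have $\bd_\ell(\be z_\ell)\notin p\Lambda_\ell$.
\end{enumerate}
Almost all primes are large. For (L1) this follows from the finiteness of the isogeny class of $E$, and for (L2) from Lemma \ref{lem: invariants}. For (L3) it holds because $\bd_\ell(\be z_\ell)\neq0$, by \eqref{eqn: e boundary} and Theorem \ref{thm: cycles}(3).

\begin{theorem}\label{thm: compare}
Suppose that $k=\Q_p$, or that $k=\F_p$, the prime $p$ is large and $\Sigma$ is the set of prime divisors of $Np$. Then $\cA_k=\cB_k=\Sel_k$.
\end{theorem}
\begin{proof}
We have $\cA_k\subseteq\cB_k\subseteq\Sel_k$. By Theorem \ref{thm: Selmer}, together with Lemma \ref{lem: invariants} or (L2), the last space has dimension $\sum_{\ell\in\Sigma}d_\ell$.

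Let $\Sigma_1=\{\ell\in\Sigma:d_\ell=1\}$. For $\ell\in\Sigma_1$, the class $z_\ell$ extends to $\cX$ by Theorem \ref{thm: cycles}(1). Applying $\be$ to an extension gives an element of $\cA_k$. The homomorphisms $\bd_\ell$ induce a $k$-linear map
\begin{equation*}
\cA_k\to\bigoplus_{\ell\in\Sigma_1}\Lambda_\ell\otimes k.
\end{equation*}
By Theorem \ref{thm: cycles}(2), the image of the element attached to $\ell$ lies in the summand $\Lambda_\ell\otimes k$. We check that it is non-zero. For $k=\Q_p$ this follows from \eqref{eqn: e boundary} and Theorem \ref{thm: cycles}(3). For $k=\F_p$ and $\ell\mid N$ it is (L3). For $k=\F_p$ and $\ell=p$, we have
\begin{equation*}
\bd_p(\be z_p)=48m(\theta_p-\hat\theta_p)\qquad\text{and}\qquad0<\deg(\theta_p-\hat\theta_p)\leq4p<p^2.
\end{equation*}
So $\bd_p(\be z_p)$ is not divisible by $p$ in $\End(\wt E_p)$, which contains $\Lambda_p$.

Our elements of $\cA_k$ are therefore linearly independent, and $\dim\cA_k\geq\#\Sigma_1=\dim\Sel_k$.
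\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $p$ be any prime, and let $\Sigma$ be the set of prime divisors of $Np$. By Theorem \ref{thm: compare} and \eqref{eqn: quotient}, the operator $\be$ kills $V_p\CH^2(\cX)$. So it kills the divisible part of the cofinitely generated group $\CH^2(\cX)[p^\infty]$, and $\be\CH^2(\cX)[p^\infty]$ is finite. By Corollary \ref{cor: Mildenhall} and Lemma \ref{lem: Albanese}, the group $T(X)[p^\infty]$ is cofinitely generated and $8\,T(X)[p^\infty]$ is finite. Hence $T(X)[p^\infty]$ is finite.

If $p$ is large, then Theorem \ref{thm: compare} and \eqref{eqn: quotient} give $\CH^2(\cX)[p]^\ve=0$. Thus $\CH^2(\cX)[p^\infty]^\ve=0$, and so $T(X)[p^\infty]=0$ by Corollary \ref{cor: Mildenhall} and Lemma \ref{lem: Albanese}. Therefore $T(X)_\tor$ is finite. Since $\CH^2(X)/T(X)$ is finitely generated by the Mordell--Weil theorem, $\CH^2(X)_\tor$ is finite as well.

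Suppose finally that $E$ is semistable and that $p$ is as in the second assertion. Then (L1) holds by hypothesis, (L2) holds by Lemma \ref{lem: invariants}, and (L3) is vacuous. So $p$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
The origin splits the integral Chow motive of $E$ as $\mathbf{1}\oplus\mathfrak{h}\oplus\mathbf{L}$, where $\mathbf{L}$ is the Lefschetz motive. So $\CH^2(E^n)$ is a finite direct sum of groups $\CH^{2-j}(\mathfrak{h}^{\otimes i})$ with $i,j\geq0$. Those with $j\geq1$ have finite torsion, and so do those with $j=0$ and $i\leq2$, by Theorem \ref{thm: main}.

Let $i\geq3$. By Theorem \ref{thm: MS}, $\CH^2(\mathfrak{h}^{\otimes i})[p^\infty]$ is a subquotient of the corresponding summand of $H^3_\et(E^i,\Q_p/\Z_p(2))$. The geometric cohomology of $\mathfrak{h}^{\otimes i}$ is concentrated in degree $i$. So this summand is zero for $i>3$, and for $i=3$ it is
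\begin{equation*}
H^0\bigl(\Q,(T_pE)^{\otimes3}\otimes\Q_p/\Z_p(-1)\bigr).
\end{equation*}
For $r\nmid Np$, its order is at most the $p$-part of the determinant of $1-\Fr_r$ on $(T_pE)^{\otimes3}(-1)$. By the Hasse bound, this determinant is a non-zero rational number independent of $p$. Using two different primes $r$, we see that the summand is finite for all $p$ and zero for almost all $p$. This proves the assertion for $E^n$.

Now let $Y$ be a surface dominated by $X$. After successive blow-ups $X'\to X$ at closed points, we get a generically finite morphism $X'\to Y$, say of degree $t$. Since $\CH^2(X')=\CH^2(X)$, pulling back and pushing forward shows that $t\CH^2(Y)_\tor$ is finite. It remains to show that $\CH^2(Y)[p^\infty]$ is cofinitely generated for each $p\mid t$.

Choose $\Sigma$ so large that it contains the divisors of $t$, and that the surfaces and the morphisms between them extend to smooth projective models over $U$. For $r\notin\Sigma$, the group $\Pic(X'_r)$ is generated by $\Pic(X_r)$ and by exceptional divisors. The latter are indexed by the primes above $r$ in the residue fields of the centers of the blow-ups. A power of such a prime is principal, and a generator is a constant function on the corresponding exceptional curve, whose boundary is a multiple of the given divisor. With Corollary \ref{cor: Mildenhall}, this shows that the boundary map for $X'$ has torsion cokernel. The same is then true for $Y$, because $\Pic(X'_r)\otimes\Q\to\Pic(Y_r)\otimes\Q$ is surjective. So $\CH^2(Y)[p^\infty]$ is a quotient of the corresponding group for the model of $Y$, which is cofinitely generated by Theorem \ref{thm: MS}.
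\end{proof}

\begin{remark}\label{rem: regulator}
For $k=\Q_p$, the set $\Sigma$ in Theorem \ref{thm: compare} is arbitrary, and the union of the spaces $\Sel_{\Q_p}$ is $H^1_g(\Q,\Sym^2V_pE)$. So, for every $p$, the classes of the cycles $\be z_\ell$ with $d_\ell=1$ form a basis of this space.
\end{remark}

\begin{remark}\label{rem: final}
The main obstacle to extending the method is Theorem \ref{thm: cycles}. Over a number field other than $\Q$, one needs cycles that distinguish the different primes above a given rational prime, and the units \eqref{eqn: unit} do not do this. For a product of two non-isogenous elliptic curves over $\Q$, one needs a cycle at every prime where the two reductions are isogenous. We do not know how to construct such cycles in either case.
\end{remark}

\end{document}
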